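\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remarka}{Remark}

\title{Optimal conditions for global strong solutions, and vacuum formation, for the compressible Navier-Stokes equations with degenerate viscosity coefficients in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional compressible Navier-Stokes equations with viscosity $\rho^\alpha$, $\alpha>\frac12$, pressure $\rho^\gamma$ and large initial data bounded away from vacuum. For $\gamma\geq\max(1,\alpha)$ we find the exact H\"older regularity of the initial density which guarantees that the strong solution is global. The threshold is $s_*=\min(\alpha,\frac{2\alpha}{\alpha+1})$. We prove global existence at the exponent $s_*$, and for $\alpha>1$ a one-sided condition on the effective velocity is enough. For every smaller exponent we construct a strong solution which reaches vacuum in finite time. We also construct such solutions with Lipschitz initial density when $1<\gamma<\alpha$. Consequently, for any $\gamma>1$, global existence holds for all Lipschitz initial densities if and only if $\alpha\leq1$.
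\end{abstract}

\section{Introduction}
This paper deals with the Cauchy problem on the real line for the system
\begin{equation}
\begin{cases}
\p_t\rho+\p_x(\rho u)=0,\\
\p_t(\rho u)+\p_x(\rho u^2)-\p_x(\rho^\alpha\p_x u)+\p_x\rho^\gamma=0,
\end{cases}
\label{NS}
\end{equation}
with $\alpha>\frac12$ and $\gamma\geq1$. Constant factors in front of the viscosity and the pressure can be removed by rescaling $t$ and $x$. The viscous shallow water system corresponds to $\alpha=1$, $\gamma=2$. A strong solution persists as long as its density stays away from zero, so the question is whether vacuum can appear in finite time.

In terms of the effective velocity $v=u+\rho^{\alpha-2}\p_x\rho$ (see \cite{BD,Ha}), the system becomes
\begin{equation}
\begin{cases}
\p_t\rho-\p_x(\rho^{\alpha-1}\p_x\rho)+\p_x(\rho v)=0,\\
\p_tv+u\p_xv+\gamma\rho^{\gamma-\alpha}(v-u)=0.
\end{cases}
\label{NSv}
\end{equation}
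The second equation has no smoothing effect. A singularity of $v_0$ therefore travels with the fluid and acts as a lasting source in the first equation. We will determine how strong this singularity may be.

Let us first review what is known. For constant viscosity, global existence with large data goes back to Kanel \cite{Ka} and to Kazhikhov and Shelukhin \cite{KS}. Hoff \cite{Ho} showed that the density stays away from zero even when the data are discontinuous (see also \cite{HS}).

For degenerate viscosity, Mellet and Vasseur \cite{MV} obtained global strong solutions for $\alpha<\frac12$, $\gamma>1$ and $H^1$ data, by means of the Bresch-Desjardins entropy. Haspot \cite{Ha} reached the range $\frac12<\alpha\leq1$, $\gamma>\alpha+\frac12$, assuming in addition that $\rho_0$ is Lipschitz. Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} treated $\alpha\leq\gamma\leq\alpha+1$ on the torus, for smooth data satisfying the sign condition $\p_xu_0\leq\rho_0^{\gamma-\alpha}$, and Kang and Vasseur \cite{KV} carried this over to the line. The most general result we know is due to Burtea and Haspot \cite{BH}. It gives global existence for $\alpha>\frac12$ and $\gamma\geq\max(1,\alpha)$ under the Oleinik condition
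\begin{equation}
v_0(x)-v_0(x')\leq K(x-x')\quad\mbox{for }x'<x,
\label{Ole}
\end{equation}
which is in effect a one-sided bound on two derivatives of $\rho_0$. Pescatore \cite{Pe} recently extended the entropy method and the method of \cite{BH} to systems with friction. For $\alpha\leq1$, estimates of $\p_x\rho^\alpha$ or $v$ in $L^p$ with large $p$ have also been used for free boundary problems \cite{JXZ} and for far field vacuum (see \cite{CLZ}, and the works of Wen and Zhang described in \cite{Zh}). The blow-up results of \cite{LLX,CLY} concern solutions which already contain vacuum. To our knowledge, no solution of (\ref{NS}) was known to reach vacuum from a density bounded below, and it was not known whether the assumptions added in \cite{Ha,BH} to those of \cite{MV} are needed at all.

Our goal is to show that some additional assumption is needed, and to find the optimal one when $\gamma\geq\max(1,\alpha)$. For $\alpha\leq1$ it suffices that $\rho_0$ be H\"older continuous with exponent $\alpha$. For $\alpha>1$ it suffices to have (\ref{Ole}) with $(x-x')^{\frac{\alpha-1}{\alpha+1}}$ in place of $x-x'$. If either exponent is lowered, vacuum can form.

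For $\alpha>1$, the lower bound on the density starts from the idea of \cite{BH}, which is to exploit the convexity of the pressure as a function of $\rho^\alpha$. Since $\p_xv$ is no longer bounded above, we apply this idea to an auxiliary density whose initial value is regularized at a scale adapted to the level of $\rho$ under consideration. To produce vacuum, we pull the fluid apart at a point where the density has a cusp. The main difficulty is to prevent the pressure from erasing the cusp. We do this with an invariant region for $(u,v)$ when $\gamma\geq\alpha$, and with barriers which follow the minimum of the density when $\gamma<\alpha$.

The results are stated in Section \ref{s2}. Global existence is proved in Section \ref{s3} and vacuum formation in Section \ref{s4}. The Appendix contains the passage to Lagrangian coordinates and the local theory.

\section{Main results}\label{s2}
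As in \cite{MV,Ha}, $\bar\rho$ is a smooth positive function which is constant on $(-\infty,-1]$ and on $[1,+\infty)$, and the two constants may differ. We always assume that
\begin{equation}
\inf\rho_0>0,\qquad \rho_0-\bar\rho\in H^1(\R),\qquad u_0\in H^1(\R).
\label{data}
\end{equation}
A strong solution on $[0,T]$ is a solution of (\ref{NS}) such that
\begin{equation}
\begin{aligned}
&\rho-\bar\rho\in L^\infty(0,T;H^1(\R)),\qquad \inf_{[0,T]\times\R}\rho>0,\\
&u\in L^\infty(0,T;H^1(\R))\cap L^2(0,T;H^2(\R)).
\end{aligned}
\label{class}
\end{equation}
We denote by $T^*$ the lifespan of the maximal strong solution (see Proposition \ref{local} below). For $0<s<2$, $C^s$ is the usual space of bounded H\"older functions, with the convention that for $s=1$ it is the space of bounded Lipschitz functions. We set
$$s_*=\min\Big(\alpha,\frac{2\alpha}{\alpha+1}\Big).$$

\begin{theorem}\label{T1}
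Let $\alpha>\frac12$ and $\gamma\geq\max(1,\alpha)$, and let $(\rho_0,u_0)$ satisfy (\ref{data}). Assume that:
\begin{itemize}
\item[(i)] if $\alpha\leq1$, then $\rho_0\in C^\alpha$;
\item[(ii)] if $\alpha>1$, then for some $K>0$ and almost every pair $x'<x$,
\begin{equation}
v_0(x)-v_0(x')\leq K(x-x')^{\frac{\alpha-1}{\alpha+1}}.
\label{oneside}
\end{equation}
\end{itemize}
Then (\ref{NS}) has a unique global strong solution: (\ref{class}) holds for every $T>0$. If moreover $\p_x\rho_0\in L^\infty(\R)$, then $v\in L^\infty((0,T)\times\R)$ for every $T>0$.
\end{theorem}
In particular the solution is global if $\rho_0\in C^{s_*}$ and $u_0\in C_c^\infty(\R)$. The exponent $s_*$ cannot be lowered.

\begin{theorem}\label{T2}
Let $\alpha>\frac12$, $\gamma\geq\max(1,\alpha)$ and $\frac12<s<s_*$. There exist data satisfying (\ref{data}) with $\bar\rho=1$, such that $\rho_0\in C^s$, $\rho_0-1$ is compactly supported and smooth outside the origin, $u_0\in C_c^\infty(\R)$, and
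$$T^*<+\infty,\qquad \lim_{t\to T^*}\ \inf_{x\in\R}\rho(t,x)=0.$$
\end{theorem}

\begin{theorem}\label{T3}
Let $1<\gamma<\alpha$. Then the conclusion of Theorem \ref{T2} holds with $s=1$, that is, with a Lipschitz initial density.
\end{theorem}

Since $s_*>1$ when $\alpha>1$, the three theorems settle the problem in the classes of data considered in \cite{Ha} and \cite{MV}.

\begin{cor}\label{C1}
Let $\alpha>\frac12$ and $\gamma>1$.
\begin{itemize}
\item[(a)] The strong solution is global for all data satisfying (\ref{data}) and $\p_x\rho_0\in L^\infty(\R)$ if and only if $\alpha\leq1$.
\item[(b)] There are always data satisfying (\ref{data}) for which vacuum forms in finite time. Thus the theorem of \cite{MV} does not extend to any $\alpha>\frac12$.
\end{itemize}
\end{cor}

\begin{remarka}
Theorem \ref{T1} contains the main theorem of \cite{Ha}. A function of $L^2(\R)$ which satisfies (\ref{Ole}) is bounded, so for data in the class (\ref{data}) condition (\ref{Ole}) implies (i) or (ii), and it is strictly stronger. On the other hand, \cite{BH} allows $u_0\in L^2(\R)$, while we keep the assumption $u_0\in H^1(\R)$ of \cite{MV,Ha}.
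\end{remarka}

\begin{remarka}
The densities in Theorem \ref{T2} behave like a positive constant plus a multiple of $|x|^s$ near the origin, so we also obtain sharp statements in Sobolev spaces when $\gamma\geq\max(1,\alpha)$. For $\frac12<\alpha<1$ and $r\geq2$, the condition $\p_x\rho_0\in L^r$ guarantees global existence if and only if $r\geq\frac1{1-\alpha}$. The condition $\rho_0-\bar\rho\in H^2$ guarantees it if and only if $\alpha\leq3$.
\end{remarka}

\begin{remarka}
Here is a heuristic explanation of $s_*$. Suppose that $\rho^\alpha\sim|y|^s$ in the mass coordinate $y$. This profile occupies a finite length if and only if $s<\alpha$. Its diffusion time at scale $\ell$ is $\ell^{2-s(1+1/\alpha)}$, and these times are summable over small dyadic scales if and only if $s<\frac{2\alpha}{\alpha+1}$. Vacuum formation requires both properties.
\end{remarka}

\begin{remarka}
When $\gamma<\alpha$ we do not determine the threshold. In particular, we leave open whether smooth data can produce vacuum in that range.
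\end{remarka}

The local theory is classical (see \cite{Sol,MV}). A short proof is given in the Appendix.

\begin{proposition}\label{local}
Under (\ref{data}), system (\ref{NS}) has a unique maximal strong solution, defined on an interval $[0,T^*)$. The time $T^*$ is bounded below in terms of $\alpha$, $\gamma$ and upper bounds for $\|\rho_0\|_{L^\infty}$, $\|1/\rho_0\|_{L^\infty}$, $\|\p_x\rho_0\|_{L^2}$ and $\|u_0\|_{H^1}$.
\end{proposition}

\section{Proof of Theorem \ref{T1}}\label{s3}
From now on all functions are expressed in the Lagrangian mass coordinate $y$, and subscripts $t$ and $y$ denote derivatives. We put
$$\tau=\frac1\rho,\qquad w=\frac{\rho^\alpha}{\alpha},\qquad q=w_y,\qquad D=\rho^{1+\alpha},\qquad p(w)=(\alpha w)^{\gamma/\alpha}=\rho^\gamma,$$
and $k=k(w)=p'(w)=\gamma\rho^{\gamma-\alpha}$. Then $v=u+q$ and (see the Appendix)
\begin{equation}
\tau_t=u_y,\qquad w_t=-Du_y,\qquad u_t-(Du_y)_y=-kq,\qquad v_t=-kq.
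\label{L}
\end{equation}
On compact subintervals of $[0,T^*)$, the functions $\tau-\tau_0$ and $w-w_0$ belong to $H^1_tH^1_y$, and $u$ belongs to $L^2_tH^2_y\cap H^1_tL^2_y$. This regularity justifies the integrations by parts below. It also justifies the maximum principle for $\p_t-\p_yD\p_y$, which is proved by testing with a positive or negative part.

\subsection{Entropy inequalities}
The two lemmas of this subsection hold for all $\alpha>\frac12$ and $\gamma\geq1$. The first combines the energy with the Bresch-Desjardins entropy, as in \cite{MV}. For Section \ref{s4} it is important that its constant does not involve $\inf\rho_0$. Let $\bar\tau(y)=1/\bar\rho(y)$ and
$$H=\int_{\bar\tau}^{\tau}(\bar\tau^{-\gamma}-\xi^{-\gamma})\,d\xi\geq0,\qquad E(t)=\int_\R\Big(\frac{u^2+v^2}{2}+2H\Big)dy.$$

\begin{lem}\label{entropy}
Let $T>0$. There is a constant $C$, depending only on $\alpha,\gamma,\bar\rho,T$ and an upper bound for $E(0)$, such that for all $t,t'\in[0,T]\cap[0,T^*)$ and $y\in\R$,
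\begin{gather}
\|u(t)\|_{L^2}+\|q(t)\|_{L^2}+\int_0^t\!\!\int_\R Du_y^2\leq C,\label{e1}\\
\rho(t,y)\leq C,\qquad \int_y^{y+1}\tau(t,z)\,dz\leq C,\label{e2}\\
\|w(t)-w(t')\|_{L^\infty}\leq C|t-t'|^{1/4}.\label{e3}
\end{gather}
\end{lem}
{\bf Proof:} We have $H_t=(\bar\tau^{-\gamma}-p)u_y$ and $kq=p_y$, so (\ref{L}) gives
$$E'+\int_\R(Du_y^2+kq^2)\,dy=-2\int_\R u\,(\bar\tau^{-\gamma})_y\,dy\leq C\sqrt E.$$
Hence $E\leq C$ and (\ref{e1}) holds.

Where $\tau\leq\frac12\inf\bar\tau$ we have $H\geq c>0$, so this set has measure at most $C$. Every point is thus within a bounded distance of a point where $w\leq C$, and $\|w_y\|_{L^2}\leq C$ yields $\rho\leq C$. The second bound in (\ref{e2}) follows from $\tau\leq C(1+H)$.

Finally $w_t=-Du_y$ is bounded in $L^2_tL^2_y$, so $\|w(t)-w(t')\|_{L^2}\leq C|t-t'|^{1/2}$. We get (\ref{e3}) from the inequality $\|f\|_{L^\infty}^2\leq2\|f\|_{L^2}\|f_y\|_{L^2}$. $\blacksquare$

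\begin{lem}\label{Linf}
Assume that $q_0\in L^\infty$. Set $\mathcal K(t)=\int_0^t\|k\|_{L^\infty}dt'$, $Q_0=\|u_0\|_{L^\infty}+\|v_0\|_{L^\infty}$ and $I(t)=\frac{Q_0}{2}(e^{2\mathcal K(t)}-1)$. Then for $t<T^*$,
$$\|u(t)\|_{L^\infty}\leq\|u_0\|_{L^\infty}+I(t),\qquad \|v(t)-v_0\|_{L^\infty}\leq I(t).$$
\end{lem}
{\bf Proof:} The equation $v_t=-k(v-u)$ shows that $v$ is bounded on compact time intervals. By (\ref{L}) and the maximum principle, both inequalities hold with $J(t)=\int_0^t\|kq\|_{L^\infty}dt'$ in place of $I$. Since $q=v-u$, we have $J'\leq\mathcal K'(Q_0+2J)$, and therefore $J\leq I$. $\blacksquare$

\subsection{Uniform bounds on the density}
In this subsection $\gamma\geq\max(1,\alpha)$. We fix $T>0$ and consider times in $[0,T]\cap[0,T^*)$. Constants may depend on $T$ and on the data. The function $p$ is convex, and by (\ref{e2}) the coefficient $k$ is bounded. We will use the potentials
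\begin{equation}
\phi(t,y)=\int_0^yv_0(z)\,dz-\int_0^tp(w(t',y))\,dt',\qquad \psi=\phi-w,
\label{pot}
\end{equation}
which satisfy $\phi_y=v$ and $\psi_y=u$. Assumptions (i) and (ii) keep their form in the variable $y$, because the change of variable is bi-Lipschitz and increasing.

\begin{proposition}\label{small}
If $\alpha\leq1$ and $\rho_0\in C^\alpha$, then $\rho\geq c>0$.
\end{proposition}
{\bf Proof:} We first check that $u$ is bounded in $L^{1/(1-\alpha)}$. For $\alpha=1$ this is Lemma \ref{Linf}. For $\alpha<1$ we argue as in \cite{Ha}. Multiply the equation for $u$ by $|u|^{r-2}u$, with $4\leq r<\infty$, and use Young's inequality to get
$$\frac1r\frac{d}{dt}\int_\R|u|^r\leq\frac{r-1}{4}\int_\R\rho^{2\gamma-1-\alpha}|u|^{r-2}\leq C\int_\R(u^2+|u|^r).$$
Here we used $2\gamma\geq1+\alpha$. Thus $u$ is bounded in $L^r$ for every finite $r\geq2$.

By (\ref{pot}),
$$w(t,y)-w(t,z)=w_0(y)-w_0(z)+\int_z^y(u_0-u(t))-\int_0^t\big[p(w(t',y))-p(w(t',z))\big]dt'.$$
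The terms on the right other than the last integral are $O(|y-z|^\alpha)$, by H\"older's inequality. Since $k$ is bounded, Gronwall's lemma gives $|w(t,y)-w(t,z)|\leq C|y-z|^\alpha$. It follows that $\rho(t,z)\leq C(\rho(t,y)+|y-z|)$. Inserting this in (\ref{e2}), we obtain
$$\log\Big(1+\frac1{\rho(t,y)}\Big)=\int_0^1\frac{dz}{\rho(t,y)+z}\leq C.\qquad\blacksquare$$

We turn to $\alpha>1$. Write $\Delta_hf(y)=f(y+h)+f(y-h)-2f(y)$ and $\phi_0=\phi(0,\cdot)$. The next lemma regularizes $\phi_0$ from one side. It uses the concave envelope, in the spirit of Hyers and Ulam \cite{HU}.

\begin{lem}\label{envelope}
Assume (\ref{oneside}). For every $\delta>0$ there is a continuous function $\tilde\phi_0$ such that
$$0\leq\tilde\phi_0-\phi_0\leq\delta,\qquad \Delta_h\tilde\phi_0\leq C\delta^{-1/\alpha}h^2\quad\mbox{for all }h>0,$$
with $C$ independent of $\delta$.
\end{lem}
{\bf Proof:} Here $s_*=\frac{2\alpha}{\alpha+1}$, and (\ref{oneside}) gives
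$$\Delta_h\phi_0(y)=\frac1h\int_y^{y+h}\!\!\int_{y-h}^y(v_0(z)-v_0(z'))\,dz'dz\leq K_1h^{s_*}.$$
Let $L=K_1^{1+1/\alpha}\delta^{-1/\alpha}$ and $f=\phi_0-Ly^2/2$. If $K_1h^{s_*}\geq\delta$, then $K_1h^{s_*}\leq Lh^2$, because $(2-s_*)/s_*=1/\alpha$. Hence $\Delta_hf\leq\delta$ for all $h$.

Consider the chord of $f$ over an interval $[a,b]$, and let $g$ be the chord minus $f$. Suppose that $g$ has a positive maximum $M$, attained at $y$, and let $h=\min(y-a,b-y)$. One of the values $g(y\pm h)$ is zero, so $-\delta\leq\Delta_hg(y)\leq-M$. Thus no chord exceeds $f$ by more than $\delta$, and the concave envelope $\hat f$ satisfies $f\leq\hat f\leq f+\delta$. We take $\tilde\phi_0=\hat f+Ly^2/2$. $\blacksquare$

\medskip
Given $0<\delta\leq1$, we define $e(t,y)$ by the differential equation
\begin{equation}
e_t=p(w)-p(w+e),\qquad e(0,\cdot)=\tilde\phi_0-\phi_0.
\label{ode}
\end{equation}
This equation can be solved in the space $C_b(\R)$ of bounded continuous functions, and $0\leq e\leq\delta$. We set
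$$\tilde w=w+e,\qquad \tilde\phi=\phi+e,\qquad \tilde k=k(\tilde w).$$
Then $\tilde w=\tilde\phi-\psi$ and $\tilde\phi_t=-p(\tilde w)$. Moreover, by convexity,
\begin{equation}
0\leq-e_t\leq\tilde ke\leq C\delta.
\label{et}
\end{equation}
The following estimate replaces the bound on the effective pressure of \cite{BH}.

\begin{lem}\label{key}
Let $t$ be such that $u(t)\in H^2$, and let $y$ be a minimum point of $\tilde w(t,\cdot)$. Then, with $C$ independent of $\delta$,
$$u_y(t,y)\leq C\delta^{-1/\alpha}+C\sup_{t'\leq t}\tau(t',y).$$
\end{lem}
{\bf Proof:} The point $y$ is fixed throughout. By the convexity of $p$,
$$\p_t\Delta_h\tilde\phi=-\Delta_h\big(p(\tilde w)\big)\leq-\tilde k\,\Delta_h\tilde w=-\tilde k\,\Delta_h\tilde\phi+\tilde k\,\Delta_h\psi.$$
With $\omega(t')=\exp(-\int_{t'}^t\tilde k)$, Lemma \ref{envelope} then gives
$$\Delta_h\tilde\phi(t)\leq C\delta^{-1/\alpha}h^2+\int_0^t\omega\,\tilde k\,\Delta_h\psi\,dt'.$$
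At time $t$ we have $\Delta_h\tilde w\geq0$, that is, $\Delta_h\psi\leq\Delta_h\tilde\phi$. For almost every $t'$, the quotient $h^{-2}\Delta_h\psi$ tends to $u_y=\tau_t$ as $h\to0$, and it is dominated by $\|u_y(t')\|_{L^\infty}$, which is integrable in time. Therefore
\begin{equation}
u_y(t,y)\leq C\delta^{-1/\alpha}+\int_0^t\omega\,\tilde k\,\tau_t\,dt'.
\label{k1}
\end{equation}

To estimate the integral, let $W(\xi)=\xi^{-\alpha}/\alpha$, let $\tau_*>0$ be the lower bound for $\tau$ given by (\ref{e2}), and put
$$G(t')=\int_{\tau_*}^{\tau(t',y)}k\big(W(\xi)+e(t',y)\big)\,d\xi.$$
Since $k$ is nondecreasing, $0\leq G\leq C\tau$. With $\beta=\frac\gamma\alpha-1\geq0$ we have $k'(z)=\beta k(z)/z$. Differentiating $G$ and using (\ref{et}), we find
$$\tilde k\,\tau_t=G'-e_t\int_{\tau_*}^\tau k'(W+e)\,d\xi\leq G'+\beta\tilde k\int_{\tau_*}^\tau\frac{e}{W+e}\,k(W+e)\,d\xi\leq G'+\beta\tilde kG.$$
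Now $\omega'=\tilde k\omega\geq0$ and $\omega(t)=1$, so an integration by parts yields
$$\int_0^t\omega\,\tilde k\,\tau_t\,dt'\leq G(t)+\beta\int_0^t\omega'G\,dt'\leq(1+\beta)\sup_{[0,t]}G.$$
Together with (\ref{k1}), this proves the lemma. $\blacksquare$

\begin{proposition}\label{large}
If $\alpha>1$ and (\ref{oneside}) holds, then $\rho\geq c>0$.
\end{proposition}
{\bf Proof:} Let $\delta_0=\min(1,\frac12\inf w_0)$ and $\delta_j=4^{-j}\delta_0$. By (\ref{e3}), $\inf_yw(t,y)$ is continuous in time. Let $t_j$ be the first time in $[0,T]\cap[0,T^*)$, if there is one, at which this infimum equals $\delta_j$. It is enough to show that $t_{j+1}-t_j\geq c$, with $c>0$ independent of $j$, whenever $t_{j+1}$ exists.

We use the construction above with $\delta=\delta_{j+1}$, and we set $n(t)=\inf_y\tilde w(t,y)$. Then $n(t_j)\geq4\delta$ and $n(t_{j+1})\leq2\delta$. On $[0,t_{j+1}]$ we have $\tau\leq C\delta^{-1/\alpha}$. As a function of time with values in $C_b(\R)$, $\tilde w$ is absolutely continuous and differentiable almost everywhere. In particular $n$ is absolutely continuous.

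Consider a time $t\leq t_{j+1}$ at which $n(t)\leq4\delta$. The infimum is attained at some point $y$, because $\tilde w\geq w$, $w(t)-w_0$ vanishes at infinity, and $4\delta<\inf w_0$. The function $\tilde w(\cdot,y)-n$ is nonnegative and vanishes at $t$, so $n'(t)=\tilde w_t(t,y)$ for almost every such $t$. At this point $w\leq4\delta$, hence $D\leq C\delta^{1+1/\alpha}$. By Lemma \ref{key} and (\ref{et}),
$$n'(t)=-Du_y+e_t\geq-C\delta^{1+1/\alpha}\delta^{-1/\alpha}-C\delta\geq-C'\delta.$$
So $n$ needs a time at least $2/C'$ to pass from $4\delta$ to $2\delta$. $\blacksquare$

\subsection{Uniform bounds for the velocity}
The next estimate holds for all $\alpha>\frac12$ and $\gamma\geq1$. It is standard when $\chi=1$ (see \cite{MV}). The localized form will be used in Section \ref{s4}.

\begin{lem}\label{vel}
Let $\chi=1$ or $\chi\in C_c^\infty(\R)$. Let $t_1\leq T$ with $t_1<T^*$, and assume that $\rho\geq c_0>0$ on $[0,t_1]\times{\rm supp}\,\chi$. Then for $t\leq t_1$,
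$$\|\chi u(t)\|_{H^1}\leq C,\qquad \|\chi(u(t)-u_0)\|_{L^\infty}\leq Ct^{1/4}.$$
The constant depends only on $\chi$, $c_0$, a bound for $\|\chi u_0\|_{H^1}$ and the quantities listed in Lemma \ref{entropy}.
\end{lem}
{\bf Proof:} The function $z=\chi u$ solves
$$z_t-Dz_{yy}=D_yz_y+f,\qquad f=-\chi kq-\chi'D_yu-2\chi'Du_y-\chi''Du.$$
On the support of $\chi$, the coefficients $D$, $1/D$ and $k$ are bounded. Moreover $D_y=(1+\alpha)\rho q$ is bounded in $L^2$, and $\|\chi'u\|_{L^\infty}\leq C(1+\|\sqrt Du_y\|_{L^2})$. By (\ref{e1}), $f$ is therefore bounded in $L^2_tL^2_y$. We also have
$$\|D_yz_y\|_{L^2}\leq C\|z_y\|_{L^2}^{1/2}\|z_{yy}\|_{L^2}^{1/2}.$$
Multiplying the equation by $-z_{yy}$ and using Young's inequality, we get
$$\frac d{dt}\|z_y\|_{L^2}^2+c\|z_{yy}\|_{L^2}^2\leq C\|z_y\|_{L^2}^2+C\|f\|_{L^2}^2.$$
Thus $z$ is bounded in $L^\infty_tH^1_y\cap L^2_tH^2_y$, and $z_t$ is bounded in $L^2_tL^2_y$. The second estimate follows in the same way as (\ref{e3}). $\blacksquare$

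\medskip
We deduce the continuation criterion
\begin{equation}
T^*<+\infty\quad\Longrightarrow\quad\lim_{t\to T^*}\inf_y\rho(t,y)=0.
\label{crit}
\end{equation}
Indeed, the limit exists by (\ref{e3}). If it were positive, $\rho$ would be bounded below on $[0,T^*)\times\R$. Lemmas \ref{entropy} and \ref{vel} would then bound all the norms appearing in Proposition \ref{local}, and the solution would extend beyond $T^*$.

Under the assumptions of Theorem \ref{T1}, Propositions \ref{small} and \ref{large} and (\ref{crit}) show that $T^*=+\infty$. The bound on $v$ follows from Lemma \ref{Linf}, since $k$ is bounded. This proves Theorem \ref{T1}.

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{s4}
By (\ref{crit}), we only have to find data for which $T^*<+\infty$.

\subsection{The initial data}
In both theorems $\frac12<s<\min(\alpha,2)$. Fix an even function $\zeta\in C_c^\infty((-3,3))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-2,2]$. For $0<\delta\leq1$ we prescribe, in the mass coordinate,
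\begin{equation}
w_0=\zeta\,(\delta+|y|^s)+\frac{1-\zeta}{\alpha},\qquad u_0=\zeta\,g(X_0),\qquad X_0(y)=\int_0^y\tau_0(z)\,dz,
\label{init}
\end{equation}
where $g$ is a smooth odd function to be chosen. The Eulerian variable is $x=X_0(y)$. The inverse map is bi-Lipschitz and smooth outside the origin, and $\p_x\rho_0=\rho_0^{2-\alpha}q_0$. Hence these data have the regularity stated in the theorems.

By uniqueness, $\rho$ is even and $u$ is odd in $y$. Thus $u(t,0)=0$, and
$$X(t,y)=\int_0^y\tau(t,z)\,dz\qquad\mbox{satisfies}\qquad X_t=u.$$

Since $\frac12<s<\alpha$, the quantities $\sup w_0$, $\|q_0\|_{L^2}$ and $X_0(3)$ are bounded independently of $\delta$. Let $M$ be such a bound for $\sup w_0$. Fix $y_0\in(0,1]$, and suppose that $u_0$ is bounded in $L^2(\R)$ and in $H^1(y_0/2,2)$ uniformly for small $\delta$. Then $E(0)$ is bounded as well. We apply (\ref{e3}), and then Lemma \ref{vel} with $\chi$ supported in $(y_0/2,2)$ and $\chi(y_0)=1$. This gives positive constants $t_1,c,C$ \emph{independent of $\delta$} such that, for $t\leq t_1$ and $t<T^*$,
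\begin{equation}
w\leq M+1,\qquad w\geq c\ \mbox{ for }|y|\geq\frac{y_0}2,\qquad |u(t,y_0)-u_0(y_0)|\leq Ct^{1/4}.
\label{short}
\end{equation}

\subsection{Proof of Theorem \ref{T2}}
Let $\bar k=k(M+1)$. Since $\gamma\geq\alpha$, we have $k\leq\bar k$ whenever (\ref{short}) holds. We choose
$$\Lambda=\frac{3\bar k}{\alpha},\qquad g(x)=3\Lambda x,\qquad y_0=1,\qquad \lambda(t)=\frac{2\Lambda}{1+2(1+\alpha)\Lambda t}.$$
By (\ref{short}), $u(t,1)\geq3\Lambda X_0(1)-Ct^{1/4}$ and $X(t,1)\leq X_0(1)+Ct$. Also, $X_0(1)$ is bounded below independently of $\delta$. So there is $t_0\in(0,t_1/2]$, independent of $\delta$, such that for $t\leq2t_0$ and $t<T^*$,
\begin{equation}
\Lambda\leq\lambda(t)\leq2\Lambda,\qquad u(t,1)\geq2\Lambda X(t,1).
\label{bdry}
\end{equation}
We assume that $T^*>2t_0$ and derive a contradiction for small $\delta$.

The first step shows that the expansion persists and protects the cusp. The quantity $u-\lambda X$ used here is reminiscent of the homogeneity estimates of B\'enilan and Crandall \cite{BC}.

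\begin{proposition}\label{invariant}
On $[0,2t_0]\times(0,1)$ we have
$$u\geq\Lambda X,\qquad X\geq e^{\Lambda t}X_0,\qquad v\geq e^{-\bar kt}s\,y^{s-1}.$$
\end{proposition}
{\bf Proof:} Let $Z=u-\lambda X$. We use (\ref{L}) and the identities $DX_y=\alpha w$, $q=v-Z-\lambda X$ and $\lambda'=-(1+\alpha)\lambda^2$. They give
$$
\begin{cases}
Z_t-(DZ_y)_y+\big((1+\alpha)\lambda-k\big)Z=(\alpha\lambda-k)v+k\lambda X,\\
v_t+kv=kZ+k\lambda X.
\end{cases}
$$
This system is cooperative, because $0\leq k\leq\alpha\lambda$, and the source $k\lambda X$ is nonnegative. By (\ref{bdry}), $Z\geq0$ at $y=0$ and at $y=1$. At time zero, $Z=\Lambda X_0\geq0$ and $v_0\geq sy^{s-1}$. Write $f_-=\max(-f,0)$. Testing the two equations with $-Z_-$ and $-v_-$, we obtain
$$\frac12\frac d{dt}\int_0^1(Z_-^2+v_-^2)\,dy\leq\alpha\lambda\int_0^1Z_-v_-\,dy.$$
By Gronwall's lemma $Z\geq0$ and $v\geq0$. Hence $X_t=u\geq\Lambda X\geq0$ and $v_t\geq-\bar kv$, which gives the result. $\blacksquare$

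\medskip
In the second step we view $X$ as a solution of the quasilinear parabolic equation
$$X_t+\big(W(X_y)\big)_y=v,\qquad W(\xi)=\frac{\xi^{-\alpha}}{\alpha}.$$
Vacuum at the origin means that the gradient of $X$ blows up at the boundary. We force this with a subsolution, as is customary in such problems (see \cite{QS}).

Choose $\kappa$ such that
\begin{equation}
e^{-\alpha\Lambda t_0}=e^{-3\bar kt_0}<\kappa<e^{-2\bar kt_0}.
\label{kappa}
\end{equation}
Let $\sigma=\max(s-1,0)$ and $b=\frac s\alpha+\sigma$. The assumption $s<s_*$ says exactly that $b<1$. For $c_1>0$ and $t_0\leq t<2t_0$, put
$$\ell(t)=\big(c_1(1-b)(2t_0-t)\big)^{\frac1{1-b}},\qquad \underline w=\kappa(\ell^2+y^2)^{s/2},\qquad \underline X=\int_0^y(\alpha\underline w)^{-1/\alpha}dz.$$
Then $\ell'=-c_1\ell^b$ and $\underline w=W(\underline X_y)$. For $0<y<1$ we have $\underline w_y\leq\kappa sy^{s-1}$, because $s<2$, and
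$$\underline X_t=C|\ell'|\int_0^y\frac{\ell\,dz}{(\ell^2+z^2)^{1+\frac s{2\alpha}}}\leq Cc_1\ell^{\sigma}\arctan\frac y\ell\leq Cc_1y^\sigma\leq Cc_1y^{s-1}.$$
By (\ref{kappa}) and Proposition \ref{invariant}, we can fix $c_1$, independent of $\delta$, so that
\begin{equation}
\underline X_t+\underline w_y\leq v=X_t+w_y\quad\mbox{on }[t_0,2t_0)\times(0,1).
\label{sub}
\end{equation}

We now choose $\delta$. If $\delta\leq(\kappa e^{\alpha\Lambda t_0}-1)\ell(t_0)^s$, then $\underline w(t_0,\cdot)\geq e^{-\alpha\Lambda t_0}w_0$ on $[0,1]$. This implies
$$\underline X(t_0,\cdot)\leq e^{\Lambda t_0}X_0\leq X(t_0,\cdot).$$
Next, $X_0(1)$ tends to $\int_0^1(\alpha z^s)^{-1/\alpha}dz<\infty$ as $\delta\to0$, and $\kappa^{-1/\alpha}<e^{\Lambda t_0}$. So for small $\delta$ and $t_0\leq t<2t_0$,
$$\underline X(t,1)\leq\kappa^{-1/\alpha}\int_0^1(\alpha z^s)^{-1/\alpha}dz\leq e^{\Lambda t_0}X_0(1)\leq X(t,1).$$
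Thus $Y=X-\underline X$ is nonnegative at $t=t_0$, at $y=0$ and at $y=1$. We test (\ref{sub}) with $Y_-$. Since $W$ is decreasing,
$$\frac12\frac d{dt}\int_0^1Y_-^2\,dy\leq\int_{\{Y<0\}}\big(W(X_y)-W(\underline X_y)\big)(X_y-\underline X_y)\,dy\leq0.$$
Hence $X\geq\underline X$. Both functions vanish at $y=0$, so their derivatives there are ordered, which means that $w(t,0)\leq\kappa\ell(t)^s$. The right-hand side tends to zero as $t\to2t_0$. This contradicts $T^*>2t_0$ and proves Theorem \ref{T2}. $\blacksquare$

\subsection{Proof of Theorem \ref{T3}}
Now $s=1$ and $1<\gamma<\alpha$. The damping coefficient $k=\gamma\rho^{\gamma-\alpha}$ is unbounded near vacuum, and the preceding argument does not apply. We will show that the density decreases so fast that $\int\|k\|_{L^\infty}dt$ stays small. Put
$$r=\frac{\gamma-1}{2\alpha}\in\Big(0,\frac12\Big),\qquad \eta=\frac1{4\alpha}.$$
We will choose small parameters $\e\leq\eta/4$, $y_0\leq1$ and $\delta\leq y_0/2$, in this order. In Steps 1 to 3, $c$ and $C$ depend only on $\alpha$ and $\gamma$.

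Let $\theta$ be a smooth odd function with $\min(z,1)\leq\theta(z)\leq\min(2z,1)$ for $z\geq0$. In (\ref{init}) we take $g(x)=\e\,\theta(x/X_0(\delta))$. On $[0,\delta]$, $\tau_0$ is decreasing and varies by a factor less than $2$, so $y/\delta\leq X_0(y)/X_0(\delta)\leq2y/\delta$. Therefore $|u_0|\leq\e$ on $\R$, $u_0=\e$ on $[\delta,2]$, and
\begin{equation}
\e\min(y/\delta,1)\leq u_0(y)\leq4\e\min(y/\delta,1)\quad\mbox{on }[0,2].
\label{u0}
\end{equation}
In particular (\ref{short}) applies. After reducing $t_1$, which depends on $\e$ and $y_0$ but not on $\delta$, we have $u(t,y_0)\geq\e/2$ for $t\leq t_1$, $t<T^*$. The quantity $Q_0$ of Lemma \ref{Linf} is bounded independently of $\delta$. So we can fix $\mathcal K_0>0$, independent of $\delta$, such that $I(t)\leq\e$ whenever $\mathcal K(t)\leq\mathcal K_0$.

Set
$$m(t)=w(t,0),\qquad \ell(t)=\min_{[0,t]}m\leq\delta.$$
Let $t_*>0$ be the supremum of the times $t<\min(t_1,T^*)$ such that
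\begin{equation}
\mathcal K\leq\mathcal K_0\quad\mbox{and}\quad m\leq(1+\eta)\ell\quad\mbox{on }[0,t].
\label{boot}
\end{equation}
We work on $[0,t_*)$. By Lemma \ref{Linf}, $|u|\leq2\e$. For $0<y<2$ we have $q-1=(v-v_0)+u_0-u$, so
\begin{equation}
|q-1|\leq\eta,\qquad (1-\eta)(\ell+y)\leq w\leq(1+\eta)(\ell+y).
\label{cone}
\end{equation}
Since $D_y/D=(1+\frac1\alpha)q/w$, our choice of $\eta$ gives
\begin{equation}
\frac{1+c}{\ell+y}\leq\frac{D_y}{D}\leq\frac4{\ell+y}.
\label{Dy}
\end{equation}

\medskip\noindent\emph{Step 1: the density does not decrease too fast.} Let
$$\bar u=8\e\Big(1-\frac{\ell^3}{(\ell+y)^3}\Big)\geq4\e\min(y/\ell,1).$$
Since $\ell$ is nonincreasing, $\bar u_t\geq0$. Since $\bar u_y>0$ and $\bar u_{yy}=-4\bar u_y/(\ell+y)$, (\ref{Dy}) gives $(D\bar u_y)_y\leq0$. On the other hand $u_t-(Du_y)_y=-kq\leq0$ on $(0,y_0)$. By (\ref{u0}) and $|u|\leq2\e$, we have $u\leq\bar u$ at $t=0$, at $y=0$ and at $y=y_0$. The maximum principle yields $u\leq\bar u$ on $(0,y_0)$, and so $u_y(t,0)\leq24\e/\ell$ for almost every $t$.

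The function $\ell$ is absolutely continuous. Almost everywhere, $\ell'=0$ on $\{m>\ell\}$ and $\ell'=m'=-(Du_y)(t,0)$ on $\{m=\ell\}$. Hence
\begin{equation}
|\ell'|\leq C\e\,\ell^{1/\alpha}.
\label{rate}
\end{equation}

\medskip\noindent\emph{Step 2: a lower barrier.} Let $N=(2/r^2)^{1/r}>1$ and
$$f=(\ell+y)^r-\frac{N\ell^{1+r}}{N\ell+y}.$$
Then $f(t,0)=0$. For $0\leq y\leq1$ we have
$$r(\ell+y)^{r-1}\leq f_y\leq\frac2\ell,\qquad f\leq2\min(y/\ell,1),\qquad |\p_\ell f|\leq C(\ell+y)^{r-1}.$$
Moreover, $(N\ell+y)^3\geq(N\ell)^{1+r}(\ell+y)^{2-r}$, so
$$f_{yy}=r(r-1)(\ell+y)^{r-2}-\frac{2N\ell^{1+r}}{(N\ell+y)^3}\geq-r(\ell+y)^{r-2}.$$
Combining these bounds with (\ref{cone}), (\ref{Dy}) and (\ref{rate}), we obtain
$$(Df_y)_y\geq c(\ell+y)^{r-1+\frac1\alpha},\qquad |f_t|\leq C\e(\ell+y)^{r-1+\frac1\alpha}.$$
Since $\frac\gamma\alpha=2r+\frac1\alpha$, we also have, on $(0,y_0)$,
$$kq\leq C(\ell+y)^{\frac\gamma\alpha-1}\leq Cy_0^r(\ell+y)^{r-1+\frac1\alpha}.$$
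Thus $\underline u=\e f/4$ satisfies
$$\underline u_t-(D\underline u_y)_y+kq\leq(-c\e+C\e^2+Cy_0^r)(\ell+y)^{r-1+\frac1\alpha}.$$
We fix $\e$, and then $y_0$, so that the right-hand side is negative. Now $\underline u\leq\frac\e2\min(y/\ell,1)$, so $\underline u\leq u$ at $t=0$, at $y=0$ and at $y=y_0$. The maximum principle gives $u\geq\underline u$ on $(0,y_0)$. Consequently
\begin{equation}
u_y(t,0)\geq c\e\,\ell^{r-1}\quad\mbox{for almost every }t.
\label{hopf}
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} By (\ref{hopf}), $m$ is decreasing. So $m=\ell$ and
$$m'\leq-c\e\,m^{r+\frac1\alpha},\qquad\mbox{where}\quad r+\frac1\alpha=\frac\gamma\alpha-r<1.$$
Since $m(0)=\delta$ and $m$ stays positive, $t_*\leq C\e^{-1}\delta^{1-r-1/\alpha}$. For small $\delta$, (\ref{cone}) and (\ref{short}) show that $m(t)$ is the minimum of $w(t,\cdot)$ over $\R$. Hence $\|k\|_{L^\infty}=k(m)$, and for $t<t_*$,
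$$\mathcal K(t)=C\int_0^tm^{\frac\gamma\alpha-1}dt'\leq\frac C\e\int_0^\delta\xi^{r-1}d\xi\leq\frac{C'}\e\,\delta^r.$$
We take $\delta$ so small that $t_*<t_1$ and $\mathcal K\leq\mathcal K_0/2$ on $[0,t_*)$. If $t_*<T^*$, both inequalities in (\ref{boot}) would be strict at $t_*$, and they would persist beyond $t_*$. This contradicts the definition of $t_*$. Therefore $T^*=t_*<+\infty$, and Theorem \ref{T3} is proved. $\blacksquare$

\section{Appendix}
\subsection*{Lagrangian coordinates}
The mass coordinate is defined by $dy=\rho\,dx-\rho u\,dt$ and $y(0,0)=0$. The inverse map is
$$x=\int_0^tu(t',0)\,dt'+\int_0^y\tau(t,z)\,dz.$$
For a strong solution, this is at each time a bi-Lipschitz diffeomorphism of $\R$ whose second derivative is in $L^2$. It therefore preserves $H^1$ and $H^2$, and the class (\ref{class}) has the same form in both systems of coordinates. The operators $\p_x$ and $\p_t+u\p_x$ become $\rho\p_y$ and $\p_t$, so (\ref{NS}) is equivalent to
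$$\tau_t=u_y,\qquad u_t-(\tau^{-1-\alpha}u_y)_y+(\tau^{-\gamma})_y=0.$$
The first equation gives $w_t=-Du_y$. Moreover $\rho^{\alpha-2}\p_x\rho=w_y$, so $v=u+q$ and $v_t=u_t-(Du_y)_y=-p_y=-kq$. This proves (\ref{L}).

\subsection*{Proof of Proposition \ref{local}}
Let $a=\rho_0^{1+\alpha}$. This function is bounded above and below, and $a_y\in L^2$. Hence $A=-\p_ya\p_y$ is a nonnegative self-adjoint operator on $L^2$, with domain $H^2$ and form domain $H^1$. For $T\leq1$ let $\mathcal Y_T=C([0,T];H^1)\cap L^2(0,T;H^2)$. The solution of $u_t+Au=f$, $u(0)=u_0$, satisfies
$$\|u\|_{\mathcal Y_T}\leq C_0\big(\|u_0\|_{H^1}+\|f\|_{L^2_tL^2_y}\big).$$
Given $\tilde u$ in the ball of radius $R$ of $\mathcal Y_T$, set
$$\tau=\tau_0+\int_0^t\tilde u_y\,dt',\qquad f=\big((\tau^{-1-\alpha}-a)\tilde u_y-\tau^{-\gamma}\big)_y.$$
Then $\|\tau-\tau_0\|_{L^\infty_tH^1_y}\leq R\sqrt T$, so $\tau\geq\frac12\inf\tau_0$ for small $T$. Since $H^1(\R)$ is an algebra, the map $\tilde u\mapsto f$, with values in $L^2_tL^2_y$, is bounded by $C(R)\sqrt T$ and has Lipschitz constant at most $C(R)\sqrt T$. For $R\geq C_0\|u_0\|_{H^1}+1$ and small $T$, the map $\tilde u\mapsto u$ is therefore a contraction of the ball. All the constants depend only on the quantities listed in the statement. Any two strong solutions with the same data are fixed points in a common ball, so they coincide for a short time, and then on their whole common interval of existence. $\blacksquare$

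\begin{thebibliography}{99}
\bibitem{BC} Ph. B\'enilan and M. G. Crandall. Regularizing effects of homogeneous evolution equations. In \textit{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981, 23--39.
\bibitem{BD} D. Bresch and B. Desjardins. Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model. \textit{Comm. Math. Phys.} 238 (2003), 211--223.
\bibitem{BH} C. Burtea and B. Haspot. New effective pressure and existence of global strong solution for compressible Navier-Stokes equations with general viscosity coefficient in one dimension. \textit{Nonlinearity} 33 (2020). arXiv:1902.02043.
\bibitem{CLZ} Y. Cao, H. Li and S. Zhu. Global regular solutions for 1-D degenerate compressible Navier-Stokes equations with large data and far field vacuum. arXiv:2206.05556.
\bibitem{CLY} Y. Cao, Y. Li and S. Yu. On blow-up to the one-dimensional Navier-Stokes equations with degenerate viscosity and vacuum. arXiv:2401.17648.
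\bibitem{CDNP} P. Constantin, T. D. Drivas, H. Q. Nguyen and F. Pasqualotto. Compressible fluids and active potentials. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020). arXiv:1803.04492.
\bibitem{Ha} B. Haspot. Existence of global strong solution for the compressible Navier-Stokes equations with degenerate viscosity coefficients in 1D. \textit{Math. Nachr.} 291 (2018). arXiv:1411.5503.
\bibitem{Ho} D. Hoff. Global solutions of the equations of one-dimensional, compressible flow with large data and forces, and with differing end states. \textit{Z. Angew. Math. Phys.} 49 (1998), 774--785.
\bibitem{HS} D. Hoff and J. Smoller. Non-formation of vacuum states for compressible Navier-Stokes equations. \textit{Comm. Math. Phys.} 216 (2001), 255--276.
\bibitem{HU} D. H. Hyers and S. M. Ulam. Approximately convex functions. \textit{Proc. Amer. Math. Soc.} 3 (1952), 821--828.
\bibitem{JXZ} S. Jiang, Z. Xin and P. Zhang. Global weak solutions to 1D compressible isentropic Navier-Stokes equations with density-dependent viscosity. \textit{Methods Appl. Anal.} 12 (2005), 239--252.
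\bibitem{Ka} Ya. I. Kanel. On a model system of equations of one-dimensional gas motion. \textit{Differentsial'nye Uravneniya} 4 (1968), 721--734.
\bibitem{KV} M.-J. Kang and A. Vasseur. Global smooth solutions for 1D barotropic Navier-Stokes equations with a large class of degenerate viscosities. \textit{J. Nonlinear Sci.} 30 (2020). arXiv:1907.12938.
\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin. Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas. \textit{Prikl. Mat. Mekh.} 41 (1977), 282--291.
\bibitem{LLX} H.-L. Li, J. Li and Z. Xin. Vanishing of vacuum states and blow-up phenomena of the compressible Navier-Stokes equations. \textit{Comm. Math. Phys.} 281 (2008), 401--444.
\bibitem{MV} A. Mellet and A. Vasseur. Existence and uniqueness of global strong solutions for one-dimensional compressible Navier-Stokes equations. \textit{SIAM J. Math. Anal.} 39 (2007/08), 1344--1365.
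\bibitem{Pe} L. Pescatore. On the no-vacuum condition for 1D compressible viscous fluids with friction. arXiv:2611.37756.
\bibitem{QS} P. Quittner and Ph. Souplet. \textit{Superlinear Parabolic Problems}. Birkh\"auser, 2007.
\bibitem{Sol} V. A. Solonnikov. The solvability of the initial-boundary value problem for the equations of motion of a viscous compressible fluid. \textit{Zap. Nauchn. Sem. LOMI} 56 (1976), 128--142.
\bibitem{Zh} X. Zhang. Singular viscosity-exponent limit for one-dimensional compressible Navier-Stokes equations with far field vacuum. arXiv:2611.07790.
\end{thebibliography}
\end{document}
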